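\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage,hyperref,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Generic Equidistribution for Laplace Eigenfunctions on Closed Manifolds without an Ergodicity Assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A generic smooth metric on a closed manifold of dimension $n\geq 2$ has a sequence of Laplace eigenfunctions that equidistribute individually, whether or not its geodesic flow is ergodic. The densities of these eigenfunctions converge to the normalized volume at any prescribed subpolynomial rate, and their gradients become isotropic. For a generic metric on the two-sphere or the two-torus, and more generally on a closed surface with conjugate points, the same sequence converges to the Liouville measure in phase space.
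\end{abstract}
\maketitle

\section{Introduction}

Much is known about the distribution of high-frequency eigenfunctions when the geodesic flow is ergodic. The quantum ergodicity theorem of Shnirelman, Zelditch and Colin de Verdi\`ere \cite{Shn74, Zel87, CdV85} then says that almost all eigenfunctions equidistribute. In negative curvature, Han \cite{Han15} and Hezari-Rivi\`ere \cite{HR16} showed that this persists down to logarithmic scales. Without ergodicity, equidistributed eigenfunctions have been obtained from large multiplicities, as on the round sphere \cite{Zel92}, or by perturbing the Laplacian into an operator that need not be the Laplacian of any metric \cite{CG18}.

Neither ergodicity nor multiplicity can be counted on for a generic metric. Its spectrum is simple \cite{Uhl76}, and KAM theory provides open sets of metrics whose flows are not ergodic. The results available in that regime point away from equidistribution. Colin de Verdi\`ere \cite{CdV09} found eigenfunctions localized on elliptic closed geodesics, Gomes \cite{Gom18} proved that typical KAM Hamiltonians are not quantum ergodic, and Gomes-Hassell \cite{GH18} found scarring on invariant tori. The local Weyl law gives equidistribution only after averaging over many eigenfunctions. This leaves a basic question: does a generic metric have even one sequence of eigenfunctions that equidistribute individually? The property in question is called weak quantum ergodicity on the base by Privat-Tr\'elat-Zuazua \cite{PTZ16}. To our knowledge, its genericity was not known on any closed manifold of dimension at least two. We prove it on all of them.

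Throughout, $M$ is closed and connected, and $d\bar v_g=dv_g/\Vol(M,g)$. An eigenfunction is a real solution of $-\Delta_g u=\lambda u$ with $\lambda>0$ and $\int_M u^2dv_g=1$. A set of metrics is generic if it contains a countable intersection of open dense sets in the $C^\infty$-topology. Subpolynomial rates, such as any negative power of $\log\lambda$, are defined below.

\begin{thm}[Main Theorem]\label{MAIN}
Let $M^n$ be a closed manifold of dimension $n\geq2$, and let $r$ be a subpolynomial rate. A generic metric $g$ on $M$ has eigenfunctions $u_k$, with simple eigenvalues $\Lambda_k\to\infty$, such that the following hold with $r_k=r(\Lambda_k)$:
\begin{enumerate}[label=\emph{(\roman*)}]
\item for every $C^1$ function $f$,
\[
\Big|\int_M f\,u_k^2\,dv_g-\int_M f\,d\bar v_g\Big|\leq r_k\|f\|_{C^1};
\]
\item for every $C^1$ symmetric $2$-tensor $\sigma$,
\[
\Big|\frac1{\Lambda_k}\int_M\sigma(\nabla u_k,\nabla u_k)\,dv_g-\frac1n\int_M\Tr_g\sigma\,d\bar v_g\Big|\leq r_k\|\sigma\|_{C^1};
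\]
\item uniformly for $x\in M$ and $r_k\leq s\leq\frac12\inj(M,g)$,
\[
\int_{B(x,s)}u_k^2\,dv_g=(1+o(1))\,\bar v_g(B(x,s)).
\]
\end{enumerate}
\end{thm}

On surfaces the conclusion lifts to phase space. We identify the unit cotangent bundle with the unit tangent bundle $SM$, and write $\mu_L$ for its Liouville probability measure.

\begin{thm}\label{PHASE}
Let $M$ be a closed surface. For a generic metric $g$, if some geodesic has a pair of conjugate points, then the sequence of Theorem \ref{MAIN} satisfies
\[
\lim_{k\to\infty}\langle Au_k,u_k\rangle=\int_{SM}a\,d\mu_L
\]
for every classical pseudodifferential operator $A$ of order zero with principal symbol $a$. In particular, $\mu_L$ is a quantum limit of a generic metric on the sphere, the projective plane, the torus and the Klein bottle.
\end{thm}

\begin{rmk}
We claim no positive density for the sequence $\{u_k\}$, and in view of \cite{Gom18} one should not expect it to have density one. The conclusion fails on any sphere of revolution whose only multiplicities are those forced by the rotations: there a quantum limit lies on one level set of the absolute value of the Clairaut integral, so its projection either misses the poles or has no bounded density near them. The proof of Theorem \ref{MAIN} adapts a perturbation argument from the theory of minimal hypersurfaces, and needs three further ingredients:
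\begin{enumerate}[label=(\alph*)]
\item A min-max theorem in which the metric and the function are deformed together, and which produces one eigenfunction instead of an average;
\item Estimates that survive when the number of parameters grows with the eigenvalue;
\item A perturbation that makes an eigenvalue simple while retaining a prescribed eigenfunction in the limit.
\end{enumerate}
\end{rmk}

\subsection*{Motivations}
The widths of the area functional are often regarded as non-linear eigenvalues, and the study of minimal hypersurfaces has borrowed its questions from spectral theory. For generic metrics, however, it has obtained answers that need no dynamical hypothesis. Irie-Marques-Neves \cite{IMN18} proved density of closed minimal hypersurfaces, and Marques-Neves-Song \cite{MNS19} proved their equidistribution on average. Song-Zhou \cite{SZ21} proved scarring along stable hypersurfaces, and X.~Li \cite{Li23} extended this to a class of complete non-compact manifolds. Here we carry their method back to the linear problem. Variation of eigenvalues was used earlier by Hassell \cite{Has10}, and then in \cite{CdV09, Gom18, GH18}, to exhibit eigenfunctions that do \emph{not} equidistribute. For recent results on other generic and flexibility properties of eigenfunctions, see \cite{FHL26, ADLT26}.

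\medskip
\noindent\textbf{Subpolynomial rates.} The rate in Theorem \ref{MAIN} is limited by the fact that a $C^\infty$-small perturbation has very small amplitude at small scales.

\begin{defn}
A subpolynomial rate is a continuous function $r:(0,\infty)\to(0,1)$ such that, as $\lambda\to\infty$, we have $r(\lambda)\to0$ and $\lambda^\epsilon r(\lambda)\to\infty$ for every $\epsilon>0$.
\end{defn}

\noindent\textbf{The discrepancy of an eigenfunction.} All three conclusions of Theorem \ref{MAIN} are controlled by one quantity. We use the norm $\|\sigma\|_{C^1}=\sup|\sigma|+\sup|\nabla\sigma|$.

\begin{defn}
For an eigenfunction $u$ of $g$ with eigenvalue $\lambda$, and a symmetric $2$-tensor $\sigma$, set
\[
\mathcal D_{g,u}(\sigma)=\frac1\lambda\int_M\sigma(\nabla u,\nabla u)\,dv_g-\frac1n\int_M\Tr_g\sigma\,d\bar v_g .
\]
The discrepancy of $u$ is $\mathbf D(g,u)=\sup\{|\mathcal D_{g,u}(\sigma)|:\|\sigma\|_{C^1(g)}\leq1\}$.
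\end{defn}

The discrepancy is continuous under $C^1$ convergence of $g$ and $H^1$ convergence of $u$. For comparison with our results, we recall the classical theorem.

\begin{thm}[\cite{Shn74, Zel87, CdV85}]\label{QE}
If the geodesic flow of $(M,g)$ is ergodic, then every orthonormal eigenbasis has a subsequence of density one whose only quantum limit is $\mu_L$.
\end{thm}

Two questions remain open after Theorems \ref{MAIN}, \ref{PHASE} and \ref{QE}.

\begin{question}
Is $\mu_L$ a quantum limit of a generic metric when $n\geq3$? What happens on surfaces that have no conjugate points but are not known to be ergodic?
\end{question}

\begin{question}
Can the rate in Theorem \ref{MAIN} be replaced by a fixed negative power of $\lambda$?
\end{question}

\subsection*{Challenges and ideas}
The idea we take from \cite{Li23}, where it follows \cite{MNS19, SZ21}, is this. Suppose that a min-max value stays uniformly close to an explicit geometric quantity along a family of metrics. Then their derivatives nearly agree somewhere in the family, and the derivative of the min-max value records where the critical object puts its mass. We apply this to the $k$-th eigenvalue, which by Weyl's law stays close to a multiple of $\Vol(M,g)^{-2/n}$.

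To prove scarring, one parameter suffices. To prove equidistribution, one must match many partial derivatives at the same point. The $k$-th eigenvalue is only Lipschitz, and at the point where the derivatives match it may be multiple. Its generalized gradient is then an average over several eigenfunctions, each of which could be localized. This is why the argument of \cite{MNS19} gives equidistribution on average.

We avoid this by never passing to the eigenvalue function. We deform a $(k-1)$-sphere of test functions, allowing each point of the sphere to move its own metric. If no single eigenfunction had the derivative predicted by Weyl's law, the whole sphere could be pushed to a lower level. With $N$ parameters available, the Borsuk-Ulam theorem forbids this once the level is below every $(k-N)$-th eigenvalue in the family. Losing $N$ indices is harmless, even when $N$ is a small power of $k$, and this is the source of the rate.

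\subsection*{Organization}
Section \ref{sectiontwo} contains the min-max theorem for families, together with the uniform Weyl law and the derivative formula needed to apply it. Section \ref{sectionthree} proves the deformation theorem, from which Theorems \ref{MAIN} and \ref{PHASE} are deduced in Section \ref{sectionfour}. The Appendix proves a rigidity statement for invariant measures on surfaces, which is used only for Theorem \ref{PHASE}.

\section{Eigenvalues in Families and Associated Min-max Theory}\label{sectiontwo}

\subsection{Min-max theory for families of symmetric matrices}

The core of the argument is finite-dimensional. The topology involved is related to that of systems of quadratic inequalities \cite{AL12}, but we need only the Borsuk-Ulam theorem and a deformation argument of the usual kind.

\begin{thm}\label{MATRIX}
Let $B$ be the closed ball of radius $\rho$ about the origin in $\R^N$, $N\geq1$. Let $A(t)$ be a real symmetric $l\times l$ matrix depending smoothly on $t$ in a neighborhood of $B$, with eigenvalues $\alpha_1(t)\leq\dots\leq\alpha_l(t)$. Suppose that $N<k\leq l$, that $a<b$, and that
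\[
\alpha_k(0)\leq b,\qquad \alpha_{k-N}(t)>a\quad\text{for all }t\in B.
\]
Then there are $t\in B$ and a unit eigenvector $v$ of $A(t)$, with eigenvalue in $[a,b]$, such that
\[
|\langle\partial_\tau A(t)v,v\rangle|\leq\frac{b-a}{\rho}\,|\tau|\qquad\text{for all }\tau\in\R^N.
\]
\end{thm}

\begin{proof}
Put $F(t,v)=\langle A(t)v,v\rangle$ and $\gamma=(b-a)/\rho$, and consider the compact set
\[
\mathcal K=\{(t,v)\in B\times S^{l-1}:a\leq F(t,v)\leq b\}.
\]
Assume that the conclusion fails. Then $|\nabla_tF|>\gamma$ at each $(t,v)\in\mathcal K$ for which $v$ is an eigenvector of $A(t)$.

We first push a sphere down to level $a$. At every point of $\mathcal K$ there is a vector $(\tau,w)$ tangent to $\R^N\times S^{l-1}$ with
\begin{equation}\label{field}
|\tau|<1/\gamma,\qquad dF(\tau,w)<-1 .
\end{equation}
Indeed, if $v$ is an eigenvector, take $w=0$ and let $\tau$ point along $-\nabla_tF$, with $1/|\nabla_tF|<|\tau|<1/\gamma$. If it is not, then $F(t,\cdot)$ is not critical at $v$, and we take $\tau=0$ and a suitable $w$. Both conditions in \eqref{field} are open and convex. A partition of unity therefore gives a smooth compactly supported vector field that satisfies the first condition everywhere and the second on $\mathcal K$. By averaging, we make it invariant under $(t,v)\mapsto(t,-v)$.

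Let $S\cong S^{k-1}$ be the unit sphere in the span of the first $k$ eigenvectors of $A(0)$, so that $F\leq b$ on $\{0\}\times S$. Flow this set for time $b-a$. The $t$-coordinate moves by at most $(b-a)/\gamma=\rho$, so it stays in $B$. Along each trajectory, $F$ decreases at rate greater than $1$ whenever its value lies in $[a,b]$. At the final time we thus have continuous maps $t:S\to B$ and $v:S\to S^{l-1}$ with
\begin{equation}\label{low}
t(-x)=t(x),\qquad v(-x)=-v(x),\qquad F(t(x),v(x))\leq a .
\end{equation}

We now show that such maps cannot exist. Fix $c$ with $a<c<\min_B\alpha_{k-N}$, and let $P(t)$ be the positive part of the matrix $c-A(t)$. It depends continuously on $t$. If $F(t,v)\leq a$, then $\langle P(t)v,v\rangle\geq c-a$, so $P(t)v\neq0$.

Given $t_0\in B$, choose $c'$ between $c$ and $\min_B\alpha_{k-N}$ that is not an eigenvalue of $A(t_0)$. Over a neighborhood of $t_0$, the spectral subspaces of $A(t)$ below $c'$ form a smooth vector bundle of rank at most $k-N-1$, which contains the range of $P(t)$. Its unit sphere bundle $Y$ is empty or has dimension at most $k-2$. Let $\mathcal L$ be the space of linear maps $\R^l\to\R^{k-1}$. The set
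\[
\{(L,(t,w))\in\mathcal L\times Y:Lw=0\}
\]
is a submanifold of codimension $k-1$. Its dimension is less than $\dim\mathcal L$, so its projection to $\mathcal L$ has measure zero. Covering $B$ by finitely many such neighborhoods, we find one $L\in\mathcal L$ that is injective on the range of $P(t)$ for every $t\in B$.

By \eqref{low}, the map $x\mapsto LP(t(x))v(x)$ from $S^{k-1}$ to $\R^{k-1}$ is continuous, odd and nowhere zero. This contradicts the Borsuk-Ulam theorem.
\end{proof}

\subsection{Uniform bound of normalized eigenvalues}

Let $0=\lambda_1(g)<\lambda_2(g)\leq\cdots$ be the eigenvalues of $-\Delta_g$, and set $\bar\lambda_j(g)=\lambda_j(g)\Vol(M,g)^{2/n}$. Weyl's law with H\"ormander's remainder \cite{Hor68} states that there is a dimensional constant $c_n>0$ such that each smooth metric $g$ satisfies
\begin{equation}\label{weyl}
|\bar\lambda_j(g)-c_nj^{2/n}|\leq C_0\,j^{1/n}\qquad\text{for all }j\geq1,
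\end{equation}
for some $C_0=C_0(g)$. The following amount of uniformity in $g$ is enough for us.

\begin{lem}\label{UNIFORM}
Every non-empty open set $\mathcal U$ of smooth metrics contains a set
\[
\mathcal U'=\{g':\|g'-g\|_{C^m(g)}<\eta\},\qquad m\geq1,\quad\eta>0,
\]
on which \eqref{weyl} holds with a single constant $C_0$.
\end{lem}

\begin{proof}
Each $\bar\lambda_j$ is a continuous function of the metric. So for each integer $C_0$, the metrics in $\mathcal U$ satisfying \eqref{weyl} form a relatively closed set. These sets cover the Baire space $\mathcal U$, so one of them has an interior point $g$. Sets of the stated form are a neighborhood basis at $g$.
\end{proof}

\subsection{The derivative formula and a min-max theorem for the Laplacian}

Fix a metric $g$. To work in the fixed Hilbert space $L^2(dv_g)$, we associate with any other metric $g'$ the quadratic form
\[
Q_{g'}(f)=\int_M|\nabla u|_{g'}^2\,dv_{g'},\qquad u=\Big(\frac{dv_g}{dv_{g'}}\Big)^{1/2}f,\qquad f\in H^1(M).
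\]
The map $f\mapsto u$ is unitary from $L^2(dv_g)$ to $L^2(dv_{g'})$, so the eigenvalues of $Q_{g'}$ are the $\lambda_j(g')$. Write $\bar Q_{g'}=\Vol(M,g')^{2/n}Q_{g'}$.

\begin{lem}\label{DERIV}
Let $\sigma$ be a smooth symmetric $2$-tensor. With all quantities on the right taken with respect to $g'$,
\begin{equation}\label{dQ}
\frac{d}{ds}\Big|_{s=0}Q_{g'+s\sigma}(f)=-\int_M\sigma(\nabla u,\nabla u)\,dv-\frac12\int_Mu\,\langle\nabla u,\nabla\Tr\sigma\rangle\,dv .
\end{equation}
If $u$ is an eigenfunction of $g'$ with eigenvalue $\lambda$, and $\bar\lambda=\lambda\Vol(M,g')^{2/n}$, then
\begin{equation}\label{dQbar}
\Big|\frac1{\bar\lambda}\,\frac{d}{ds}\Big|_{s=0}\bar Q_{g'+s\sigma}(f)+\mathcal D_{g',u}(\sigma)\Big|\leq\frac{\sup|\nabla\Tr\sigma|}{2\sqrt\lambda}.
\end{equation}
\end{lem}

\begin{proof}
At $s=0$, the derivative of the dual metric is $-\sigma$ with raised indices, that of $dv$ is $\frac12\Tr\sigma\,dv$, and that of $u$ is $-\frac14u\Tr\sigma$. The two resulting multiples of $\int\Tr\sigma\,|\nabla u|^2$ cancel, and \eqref{dQ} remains. The logarithmic derivative of $\Vol^{2/n}$ is $\frac1n\int\Tr\sigma\,d\bar v$. Combining this with \eqref{dQ}, $\|u\|_{L^2}=1$ and $\|\nabla u\|_{L^2}=\sqrt\lambda$ gives \eqref{dQbar}.
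\end{proof}

\begin{thm}\label{MINMAX}
Let $\mathcal V$ be a space of smooth symmetric $2$-tensors of finite dimension $N\geq1$, with a Euclidean norm $|\cdot|_{\mathcal V}$. Let $B\subset\mathcal V$ be the closed ball of radius $\rho$ about the origin, and assume that $g+t$ is a metric for all $t\in B$. Suppose that $k>N$, that $0<a<b$, and that
\[
\bar\lambda_k(g)\leq b,\qquad\bar\lambda_{k-N}(g+t)>a\quad\text{for all }t\in B.
\]
Then some $g'\in g+B$ has an eigenfunction $u$ whose eigenvalue $\lambda$ satisfies $\lambda\Vol(M,g')^{2/n}\in[a,b]$, and for which
\[
|\mathcal D_{g',u}(\sigma)|\leq\frac{b-a}{a\rho}\,|\sigma|_{\mathcal V}+\frac{\sup|\nabla\Tr_{g'}\sigma|}{2\sqrt\lambda}\qquad\text{for all }\sigma\in\mathcal V.
\]
\end{thm}

\begin{proof}
For $l\geq k$, let $Z_l$ be the span of the first $l$ members of a real orthonormal eigenbasis of $g$. Let $A_l(t)$ be the matrix of $\bar Q_{g+t}$ restricted to $Z_l$. Its $k$-th eigenvalue at $t=0$ is $\bar\lambda_k(g)$. By the Courant-Fischer principle, its $(k-N)$-th eigenvalue is at least $\bar\lambda_{k-N}(g+t)$. Theorem \ref{MATRIX} gives $t_l\in B$, $\beta_l\in[a,b]$ and $f_l\in Z_l$ with $\|f_l\|_{L^2}=1$, such that
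\begin{equation}\label{gal}
\bar Q_{g+t_l}(f_l,\phi)=\beta_l\langle f_l,\phi\rangle\quad(\phi\in Z_l),\qquad
\Big|\frac d{ds}\Big|_{s=0}\bar Q_{g+t_l+s\sigma}(f_l)\Big|\leq\frac{b-a}\rho|\sigma|_{\mathcal V}\quad(\sigma\in\mathcal V).
\end{equation}
The $f_l$ are bounded in $H^1$. Along a subsequence, $t_l\to t$, $\beta_l\to\beta$, and $f_l\to f$ weakly in $H^1$ and strongly in $L^2$. Put $g'=g+t$. Since $\bigcup_lZ_l$ is dense in $H^1$, the function $f$ is a unit eigenvector of $\bar Q_{g'}$ with eigenvalue $\beta$. Moreover,
\[
\bar Q_{g'}(f_l)=\beta_l+o(1)\to\beta=\bar Q_{g'}(f),
\]
so the convergence is strong in $H^1$. By \eqref{dQ}, the inequality in \eqref{gal} passes to the limit. Now apply \eqref{dQbar} with $\bar\lambda=\beta\geq a$.
\end{proof}

\subsection{A rigidity theorem for invariant measures on surfaces}

In dimension two, an invariant measure is often determined by its projection to the base. Call a probability measure on $SM$ \emph{balanced} if it is invariant under the geodesic flow and under $v\mapsto-v$, and projects to $\bar v_g$.

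\begin{thm}\label{RIGID}
Let $(M,g)$ be a closed surface such that
\begin{enumerate}[label=\emph{(\alph*)}]
\item some geodesic has a pair of conjugate points;
\item all closed geodesics, including iterates, are non-degenerate;
\item some balanced measure is supported in the closure of the union of the closed orbits.
\end{enumerate}
Then $\mu_L$ is the only balanced measure.
\end{thm}

The proof is given in the Appendix. It uses the Fourier analysis of Guillemin-Kazhdan \cite{GK80} and fiberwise holomorphic invariant distributions, whose wave front sets are studied by Bohr-Lefeuvre-Paternain \cite{BLP24}. Invariant measures with uniform projection are also the subject of recent work of Han \cite{Han26}. We include the proof for completeness, and claim no priority for rigidity statements of this type.

Conditions (b) and (c) are generic. For (b), this is the bumpy metric theorem \cite{Ano82}. For (c), Li-Staffa \cite{LS23} proved that a generic metric on a closed surface has closed geodesics $\gamma_1,\gamma_2,\ldots$ with
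\[
\lim_{k\to\infty}\frac{\sum_{i\leq k}\int_{\gamma_i}f}{\sum_{i\leq k}\operatorname{Length}(\gamma_i)}=\int_Mf\,d\bar v_g\qquad\text{for all }f\in C^\infty(M).
\]
Lift these averages to $SM$, using both orientations with equal weight. Any weak limit is a measure as in (c). Incidentally, under (a) and (b), Theorem \ref{RIGID} shows that this limit is $\mu_L$, so these closed geodesics equidistribute in $SM$ as well.

\section{Metric deformation and approximation by eigenfunctions}\label{sectionthree}

The eigenvalue given by Theorem \ref{MINMAX} may be multiple. An arbitrary perturbation that splits it could replace $u$ by quite different elements of the eigenspace. Our first lemma prevents this. It is in the tradition of \cite{Uhl76, BU83}.

\begin{lem}\label{SIMPLE}
Let $u$ be an eigenfunction of $g$ with eigenvalue $\lambda$. There is $f\in C^\infty(M)$ such that, for small $s\neq0$, the metric $(1+sf)g$ has a simple eigenvalue $\lambda_s$ with eigenfunction $u_s$, where $\lambda_s\to\lambda$ and $u_s\to u$ in $H^1$ as $s\to0$.
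\end{lem}

\begin{proof}
Let $E$ be the real eigenspace of $\lambda$, and let $E'$ be the orthogonal complement of $u$ in $E$. If $E'=0$, take $f=0$. Otherwise, we claim that there is $\phi\in C^\infty(M)$ with
\begin{equation}\label{phi}
\int_M\phi\,uv\,dv_g=0\quad(v\in E),\qquad\int_M\phi\,v^2\,dv_g>0\quad(v\in E'\setminus\{0\}).
\end{equation}
The functions $\phi$ satisfying the first condition define a linear space of quadratic forms $v\mapsto\int\phi v^2$ on $E'$. Suppose that this space misses the open cone of positive definite forms. By separation, it is annihilated by a non-zero functional that is non-negative on the cone. Such a functional has the form $q\mapsto\sum_iq(v_i)$ with non-zero $v_i\in E'$. Thus $\sum_iv_i^2$ is orthogonal to every smooth function orthogonal to the finite-dimensional space $uE$. It therefore lies in $uE$, and so $v_1$ vanishes wherever $u$ does.

Let $\Omega$ be a nodal domain of $u$. The restrictions of $u$ and $v_1$ to $\Omega$ lie in $H^1_0(\Omega)$ and are Dirichlet eigenfunctions with eigenvalue $\lambda$, unless $v_1|_\Omega=0$. Since $u$ has a sign on $\Omega$, this is the first Dirichlet eigenvalue, which is simple. Hence $v_1$ is a multiple of $u$ on $\Omega$, and on all of $M$ by unique continuation. This contradicts $0\neq v_1\perp u$, and proves \eqref{phi}.

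For $v,w\in E$ we have $\langle\nabla v,\nabla w\rangle=\frac12\Delta(vw)+\lambda vw$. Polarizing \eqref{dQ} with $\sigma=fg$ and integrating by parts, we obtain
\[
\frac d{ds}\Big|_{s=0}Q_{(1+sf)g}(v,w)=\int_Mvw\,\Big(\frac{n-2}4\Delta-\lambda\Big)f\,dv_g .
\]
Since $n\geq2$ and $\lambda>0$, the operator $\frac{n-2}4\Delta-\lambda$ is bijective on $C^\infty(M)$. Choose $f$ whose image is $\phi$. By \eqref{phi}, the displayed form on $E$ has $0$ as a simple eigenvalue, with eigenvector $u$.

The forms $Q_{(1+sf)g}$ depend analytically on $s$ and have the fixed domain $H^1$. By analytic perturbation theory \cite[Chapter VII]{Kat}, the eigenvalue $\lambda$ splits into analytic branches. Their slopes are the eigenvalues of the displayed form, and their eigenvectors converge to eigenvectors of that form. Exactly one branch has slope zero. It is simple for small $s\neq0$, and its eigenfunction, with the right sign, converges to $u$ in $L^2$. The energies converge as well, so the convergence holds in $H^1$.
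\end{proof}

Next we choose the parameter spaces. For $R\geq1$, let $\mathcal V_R$ be spanned by the symmetric $2$-tensors that are eigentensors of the connection Laplacian $\nabla^*\nabla$ of $g$, with eigenvalue at most $R^2$. We give it the $L^2$ norm. It is non-zero, since it contains $g$.

\begin{lem}\label{BAND}
For each $m\geq1$ there is $C=C(g,m)$ such that
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\dim\mathcal V_R\leq CR^n$;
\item $\|\sigma\|_{C^j}\leq CR^{j+n}\|\sigma\|_{L^2}$ for $\sigma\in\mathcal V_R$ and $0\leq j\leq m$;
\item if $\|\tau\|_{C^1}\leq1$, there is $\sigma\in\mathcal V_R$ with $\|\sigma\|_{L^2}\leq C$ and $\|\tau-\sigma\|_{C^0}\leq CR^{-1/(n+1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (i) is the Weyl bound for $\nabla^*\nabla$. Item (ii) follows from elliptic estimates and the embedding $H^{j+n}\subset C^j$. For (iii), mollify $\tau$ at scale $\kappa\leq 1$ to get $\tau_\kappa$ with $\|\tau-\tau_\kappa\|_{C^0}\leq C\kappa$ and $\|\tau_\kappa\|_{H^{n+1}}\leq C\kappa^{-n}$. Let $\sigma$ be the orthogonal projection of $\tau_\kappa$ to $\mathcal V_R$. Then $\|\sigma\|_{L^2}\leq C$, and
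\[
\|\tau_\kappa-\sigma\|_{C^0}\leq C\|\tau_\kappa-\sigma\|_{H^n}\leq CR^{-1}\kappa^{-n}.
\]
Take $\kappa=R^{-1/(n+1)}$.
\end{proof}

We can now prove the deformation theorem.

\begin{thm}\label{DT}
Let $\mathcal U$ be a non-empty open set of smooth metrics on $M^n$, $n\geq2$. There is $\epsilon>0$ with the following property. For every $L>0$, some metric $g''\in\mathcal U$ has a simple eigenvalue $\lambda>L$ whose eigenfunction $u$ satisfies
\[
\mathbf D(g'',u)<\lambda^{-\epsilon}.
\]
\end{thm}

\begin{proof}
Take $g$, $m$, $\eta$, $C_0$ and $\mathcal U'\subset\mathcal U$ from Lemma \ref{UNIFORM}. After decreasing $\eta$, all metrics in $\mathcal U'$ have comparable volumes, and define comparable $C^0$ and $C^1$ norms on tensors. Below, $C$ denotes constants that may depend on these data but not on the large integer $k$. Set
\[
\delta=\frac1{2n(m+n+1)},\qquad R=k^\delta,\qquad\rho=R^{-(m+n+1)}=k^{-1/(2n)} .
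\]
Let $N=\dim\mathcal V_R$, and let $B\subset\mathcal V_R$ be the closed ball of radius $\rho$. By Lemma \ref{BAND}, $N\leq Ck^{n\delta}$, and $\|t\|_{C^m}\leq C/R$ for $t\in B$. So for large $k$,
\[
N\leq k^{1/2},\qquad g+B\subset\mathcal U'.
\]
Since $n\geq2$,
\[
(k-N)^{2/n}\geq k^{2/n}\Big(1-\frac Nk\Big)\geq k^{2/n}-k^{1/n}.
\]
By \eqref{weyl}, the hypotheses of Theorem \ref{MINMAX} therefore hold for large $k$ with
\[
a=c_nk^{2/n}-C_1k^{1/n},\qquad b=c_nk^{2/n}+C_1k^{1/n},\qquad C_1=C_0+c_n+1 .
\]
We obtain $g'\in\mathcal U'$ and an eigenfunction $u'$ of $g'$, with eigenvalue $\lambda'$ comparable to $k^{2/n}$. Using Lemma \ref{BAND}(ii), for $\sigma\in\mathcal V_R$ we have
\begin{equation}\label{onV}
|\mathcal D_{g',u'}(\sigma)|\leq C\Big(\frac{k^{-1/n}}\rho+k^{-1/n}R^{n+1}\Big)\|\sigma\|_{L^2}\leq Ck^{-1/(2n)}\|\sigma\|_{L^2}.
\end{equation}
For every continuous tensor $\tau$, the definition gives $|\mathcal D_{g',u'}(\tau)|\leq C\|\tau\|_{C^0}$. Together with \eqref{onV} and Lemma \ref{BAND}(iii), this yields
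\[
\mathbf D(g',u')\leq C\big(k^{-1/(2n)}+k^{-\delta/(n+1)}\big)\leq C(\lambda')^{-\frac{n\delta}{2(n+1)}} .
\]
Take $\epsilon=\delta/4$. Since $\frac n{2(n+1)}\geq\frac13$, for large $k$ we have both $\lambda'>L$ and $\mathbf D(g',u')<(\lambda')^{-\epsilon}$.

Finally, apply Lemma \ref{SIMPLE} to $(g',u')$. For small $s\neq0$, the metric $g''=(1+sf)g'$ lies in $\mathcal U$, and the two strict inequalities persist for its simple eigenvalue $\lambda_s$ and the eigenfunction $u_s$.
\end{proof}

\section{Generic Equidistribution for Laplace eigenfunctions}\label{sectionfour}

\begin{proof}[Proof of Theorem \ref{MAIN}]
For $L\in\mathbb N$, let $\mathcal M_L$ be the set of metrics $g$ that have a simple eigenvalue $\lambda>L$ whose eigenfunction satisfies
\[
\mathbf D(g,u)<r(\lambda)^{n+2}.
\]
A simple eigenvalue stays simple under small changes of the metric, and it varies continuously together with its eigenfunction in $H^1$. Hence $\mathcal M_L$ is open. For each $\epsilon>0$, we have $\lambda^{-\epsilon}<r(\lambda)^{n+2}$ for large $\lambda$. Hence $\mathcal M_L$ is dense by Theorem \ref{DT}.

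Let $g$ belong to the generic set $\bigcap_L\mathcal M_L$. It has eigenfunctions $u_k$, with simple eigenvalues $\Lambda_k\to\infty$, such that $\mathbf D(g,u_k)<r_k^{n+2}$. This gives (ii).

For a $C^1$ function $f$, integration by parts shows that
\[
\int_Mfu_k^2\,dv_g-\int_Mf\,d\bar v_g=\mathcal D_{g,u_k}(fg)+\frac1{\Lambda_k}\int_Mu_k\langle\nabla u_k,\nabla f\rangle\,dv_g .
\]
Consequently, for large $k$,
\begin{equation}\label{strong}
\Big|\int_Mfu_k^2\,dv_g-\int_Mf\,d\bar v_g\Big|\leq\big(\sqrt n\,r_k^{n+2}+\Lambda_k^{-1/2}\big)\|f\|_{C^1}\leq(\sqrt n+1)\,r_k^{n+2}\|f\|_{C^1}.
\end{equation}
After discarding finitely many terms of the sequence, we obtain (i).

For (iii), put $\kappa=r_k^{1/2}$. Choose functions $f^\pm$ with $\|f^\pm\|_{C^1}\leq C/(\kappa s)$ and
\[
\mathbf 1_{B(x,(1-\kappa)s)}\leq f^-\leq\mathbf 1_{B(x,s)}\leq f^+\leq\mathbf 1_{B(x,(1+\kappa)s)} .
\]
Applying \eqref{strong} to $f^\pm$ and using $s\geq r_k$, we get
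\[
\Big|\int_{B(x,s)}u_k^2\,dv_g-\bar v_g(B(x,s))\Big|\leq C\kappa s^n+\frac{Cr_k^{n+2}}{\kappa s}\leq Cr_k^{1/2}s^n .
\]
Since $\bar v_g(B(x,s))\geq C^{-1}s^n$, this proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{PHASE}]
Intersect the generic set above with the generic set on which conditions (b) and (c) of Theorem \ref{RIGID} hold. Let $g$ be a metric in the intersection that has conjugate points.

We use the standard properties of quantum limits; see \cite{CdV85} or \cite[Chapter 5]{Zwo12}. Every subsequence of $\{u_k\}$ has a further subsequence along which $\langle Au_k,u_k\rangle\to\int a\,d\mu$ for all $A$, where $\mu$ is a flow-invariant probability measure on $SM$. Since the $u_k$ are real, $\mu$ is invariant under $v\mapsto-v$. By Theorem \ref{MAIN}(i), it projects to $\bar v_g$. So $\mu$ is balanced, and $\mu=\mu_L$ by Theorem \ref{RIGID}. The whole sequence therefore converges.

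Every metric on the sphere or the projective plane has conjugate points, because the universal cover is compact. On the torus and the Klein bottle, a metric without conjugate points is flat by Hopf's theorem \cite{Hop48}, and flat metrics violate (b). This proves the last assertion.
\end{proof}

\section{Appendix: Proof of Theorem \ref{RIGID}}

\begin{proof}
The hypotheses and all balanced measures lift to the orientable double cover, so we assume that $M$ is oriented. Let $\varphi_s$ be the geodesic flow, $X$ its generator, $V$ the generator of rotations in the fibers, and $K$ the Gauss curvature. We use the following formulas; see \cite{GK80, PSU23}. The fields $X$, $V$, $[X,V]$ form a frame, and $[X,[X,V]]=-KV$. In isothermal coordinates $g=e^{2\psi}|dz|^2$, with fiber angle $\theta$, we have $V=\partial_\theta$ and $X=\eta_++\eta_-$, where
\begin{align*}
\eta_+(he^{ik\theta})&=e^{(k-1)\psi}\,\partial(e^{-k\psi}h)\,e^{i(k+1)\theta},\\
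\eta_-(he^{ik\theta})&=e^{-(k+1)\psi}\,\bar\partial(e^{k\psi}h)\,e^{i(k-1)\theta}.
\end{align*}

Let $\mathcal C\subset SM$ be the set of vectors whose geodesic has a pair of conjugate points. It is invariant, and non-empty by (a). It is open because zeros of non-trivial solutions of the Jacobi equation $J''+KJ=0$ are simple.

Let $\zeta\neq0$ be a covector at $v\in SM$ with $\zeta(X)=0$, and let $\zeta_s$ be its transport to $\varphi_sv$ by the flow. For any vector field $Y$ we have $\frac d{ds}\zeta_s(Y)=\zeta_s([X,Y])$. Hence $J(s)=\zeta_s(V)$ is a non-trivial solution of the Jacobi equation. By Sturm's separation theorem,
\begin{equation}\label{sign}
s\mapsto\zeta_s(V)\ \text{ takes both signs whenever }v\in\mathcal C .
\end{equation}

\medskip
\noindent\textbf{Step 1: an invariant distribution.} Let $\mu$ be balanced, with fiber probability measures $\mu_x$. We identify measures with distributions by means of $\mu_L$, and expand
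\[
\mu=\sum_{k\ \mathrm{even}}m_k,\qquad m_k=h_k(x)e^{ik\theta},\qquad h_k(x)=\int e^{-ik\theta}\,d\mu_x .
\]
Here $m_0=1$, $m_{-k}=\overline{m_k}$ and $|m_k|\leq1$. The odd modes vanish by symmetry. The equation $X\mu=0$ reads $\eta_+m_k+\eta_-m_{k+2}=0$ for all even $k$. Since $\eta_\pm m_0=0$, the distribution
\[
G_\mu=1+2\sum_{k>0}m_k
\]
satisfies $XG_\mu=0$ and $\re G_\mu=\mu$.

\medskip
\noindent\textbf{Step 2: $G_\mu$ is smooth on $\mathcal C$.} The set $\WF(G_\mu)$ is invariant under the flow and contained in $\{\zeta(X)=0\}$. Take cutoffs $\chi_1(x)$ and $\chi_2(\theta)$ in a coordinate patch. For $\kappa<0$ and any $p>1$, the Fourier transform of $\chi_1\chi_2G_\mu$ at $(\xi,\kappa)$ is bounded by
\[
C\sum_{k\geq0}|\widehat{\chi_2}(\kappa-k)|\leq C_p(1+|\kappa|)^{-p}.
\]
It thus decays rapidly in every closed cone contained in $\{\kappa<0\}$, so $\WF(G_\mu)\subset\{\zeta(V)\geq0\}$. By invariance and \eqref{sign}, there is no wave front set over $\mathcal C$.

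\medskip
\noindent\textbf{Step 3: if $G_\mu$ is constant on a non-empty open set, then $\mu=\mu_L$.} We may take the set to be a product $U\times I$ in coordinates $(x,\theta)$. For $\chi\in C^\infty_c(U)$, the power series
\[
\int\chi\,dx+2\sum_{k>0}w^k\int\chi h_k\,dx
\]
has bounded coefficients. Its distributional boundary value on $|w|=1$ is constant on the arc $I$, so the series is constant. Hence $m_k=0$ over $U$ for all $k>0$.

Suppose that $k>0$ is the least index with $m_k\neq0$. Then $\eta_-m_k=-\eta_+m_{k-2}=0$, so $e^{k\psi}h_k$ is holomorphic in each chart. It vanishes on $U$ and $M$ is connected, so $m_k=0$. This contradiction shows that $\mu=\mu_L$.

\medskip
\noindent\textbf{Step 4: closed orbits are dense in an open subset of $\mathcal C$.} Let $\nu$ be the measure in (c). Suppose that $\nu(\mathcal C)=0$. On a product neighborhood $U\times I\subset\mathcal C$, we then have $\nu_x(I)=0$ for almost every $x$. The formula for the conjugate function gives, on $U\times I$,
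\[
\im G_\nu=\int\cot\frac{\theta-\theta'}2\,d\nu_x(\theta'),\qquad V\im G_\nu=-\frac12\int\frac{d\nu_x(\theta')}{\sin^2\frac{\theta-\theta'}2}\leq-\frac12 .
\]
By Step 2, $\im G_\nu$ is a smooth invariant function on $\mathcal C$. Its differential is transported by the flow, annihilates $X$, and is everywhere negative on $V$. This contradicts \eqref{sign}.

So $\nu(\mathcal C)>0$. By Step 2, $\nu$ has a smooth density on $\mathcal C$, and this density is positive on some non-empty connected open set $W\subset\mathcal C$. By (c), closed orbits are dense in $W$.

\medskip
To conclude, let $\mu$ be any balanced measure. At a point of $W$ on a closed orbit, $dG_\mu$ annihilates $X$ and is fixed by the linearized return map. It therefore vanishes by (b). By density, $dG_\mu=0$ on $W$, and Step 3 gives $\mu=\mu_L$.
\end{proof}

\end{document}
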